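\documentclass[10pt,a4paper]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}
\title{Transport noise prevents singularities in parabolic systems\\ via maximal $L^p$-regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Solutions of uniformly parabolic systems can become singular in finite time. Beck and Flandoli asked whether noise can prevent this, and we show that it can. Consider a quasilinear parabolic system $\partial_tu=\Div(A(u)\nabla u)$ on the torus with bounded Lipschitz coefficients. A divergence-free Stratonovich transport noise of large intensity and correlation length $\eps$ makes the solution regular for all times, outside an event whose probability is bounded by a power of $\eps$. The proof combines Hornung's freezing and cut-off iteration with a maximal $L^p$-regularity estimate that is uniform in $\eps$. The result applies to the example of Star\'a and John and to cross-diffusion systems. For linear systems with bounded measurable coefficients, we prove that a strong Brownian translation makes all solutions H\"older continuous almost surely.
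\end{abstract}

\section{Introduction}

The subject of this article is the effect of noise on the singularities of parabolic systems such as
\begin{equation}\label{det}
\partial_tu=\Div(A(u)\nabla u),\qquad u:[0,\infty)\times\T^d\to\R^m,
\end{equation}
and of their linear counterparts with bounded measurable coefficients $A(t,x)$. Systems of this type describe the coupled diffusion of several quantities. For $m=1$, solutions are H\"older continuous by the theorem of De Giorgi and Nash. For systems this holds only under additional structure, for instance closeness to the heat equation (see \cite{Kos}). Star\'a and John \cite{SJ} found linear and quasilinear systems in dimension $d\ge3$ whose solutions start smooth and become singular. Mooney \cite{Moo} did the same for $d=2$.

Beck and Flandoli \cite{BF} extended the regularity theory near the heat equation to random perturbations, and they asked whether noise can prevent singularities in the remaining cases. For linear systems with a strong Brownian translation, they proved that the \emph{mean} of the solution is regular. They left the question open for the solution itself. We give a positive answer for both linear and quasilinear systems. In the quasilinear case a translation has no effect, so we consider
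\[
(\mathrm{QS})\quad
\begin{cases}
du=\Div(A(u)\nabla u)\,dt+\sqrt\mu\,\sum_n(b_n\cdot\nabla)u\circ d\beta_n,\\
u(0)=u_0,
\end{cases}
\]
with divergence-free vector fields $b_n$ that oscillate on a small scale $\eps$. This noise only stirs the solution. On its own it preserves every $L^q$-norm.

Noise of this kind is known to suppress blow-up in several semilinear equations. The mechanism goes back to Galeati \cite{Gal}: as $\eps\to0$, the noise acts on large scales like an additional diffusion $\mu\Delta$. It was used by Flandoli and Luo \cite{FL} for the vorticity equation, by Flandoli, Galeati and Luo \cite{FGL} for a class of semilinear equations, and by Agresti \cite{Ag1} for reaction-diffusion systems. The last paper also stresses the need for linear estimates that are uniform in the noise. The strongest result in this line, and the closest to ours, is Agresti's theorem \cite{Ag2} that a suitable transport noise makes the periodic 3D Navier--Stokes equations globally smooth with high probability (see also \cite{ABL,Zha}). In all these works the nonlinearity has lower order than the viscous term. Global regularity for quasilinear equations with transport noise was obtained in \cite{ASV} from a De Giorgi--Nash estimate, which is not available for general systems. To our knowledge, transport noise has not previously been shown to prevent the singularities of \eqref{det} or of its linear counterpart.

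Our strategy is the one that Hornung \cite{Hor} introduced for the local theory of quasilinear stochastic equations and that was developed further in \cite{AV1}. One freezes the coefficient at a stopping time and cuts off the remainder, which then is a small perturbation in a maximal regularity norm. Repeating this step leads to a blow-up alternative. The scheme tolerates no loss of derivatives. To obtain a global result from it, we need maximal regularity with a constant that does not depend on $\eps$. Theorem \ref{thm:lin} provides it, for random coefficients that are only required to be almost constant on parabolic cylinders of size $\eps$. Its proof treats three ranges of scales separately:
\begin{itemize}
\item far above $\eps$, the martingale term is small and $\mu\Delta$ dominates;
\item on intermediate scales, a local energy inequality applies;
\item far below $\eps$, the noise is a translation.
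\end{itemize}
The estimate is a stochastic relative of the uniform bounds of Avellaneda and Lin \cite{AL} in homogenisation.

We then run the iteration until the oscillation of $u$ on scale $\eps$ reaches a fixed threshold, at a time $\sigma$. Up to this time the linear estimate controls a H\"older norm of $u$ uniformly in $\eps$, so the threshold is unlikely to be reached. For $p>d+2$ and $\mu$ above a constant that does not depend on $u_0$, Theorem \ref{thm:main} gives
\[
\PP(\sigma<\infty)\le C\,\eps^{\,p-d-2}\,\|u_0\|_{B^{1-2/p}_{p,p}}^p .
\]

In Section \ref{sec:meas} we turn to linear systems with measurable coefficients and to the noise proposed in \cite{BF}. There we obtain almost sure regularity with any prescribed H\"older exponent below one. The proof combines averaging along Brownian paths, as in \cite{Dav}, with the compactness method of \cite{AL}. Section \ref{sec:ex} contains a periodic system that does blow up without noise, and an application to cross-diffusion. We do not treat boundaries or coefficients depending on $\nabla u$. For quasilinear systems we do not claim regularity with probability one.

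\section{Preliminaries}

We fix a filtered probability space satisfying the usual conditions, with independent $(\cF_t)$-Brownian motions $\beta_n$. Sums over $n$ are finite, and no constant depends on the number of terms. Throughout, $\T^d=\R^d/\mathbb Z^d$ and
\[
d\ge2,\qquad m\geq1,\qquad p>d+2,\qquad \alpha=1-\tfrac{d+2}{p}.
\]

\subsection{Function spaces}
We write $\|\cdot\|_q$ for the norm of $L^q(\T^d)$. For families $g=(g_n)$ we use the Euclidean norm in $n$ pointwise. The space of initial values is $E_p=B^{1-2/p}_{p,p}(\T^d;\R^m)\hookrightarrow C^\alpha$. For a stopping time $\sigma\le\infty$ put
\[
\tn{f}_\sigma=\Big(\E\int_0^\sigma\|f(t)\|_p^p\,dt\Big)^{1/p},\qquad
\|u\|_{\cE_\sigma}=\Big(\E\sup_{t\le\sigma}\|u(t)\|_{E_p}^p\Big)^{1/p}+\tn{\nabla u}_\sigma .
\]
For deterministic $T\le\infty$, $\cE_T$ is the Banach space of adapted continuous $E_p$-valued processes for which this norm is finite. The parabolic oscillation on scale $r$ is
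\[
\osc_r(f)=\sup\{|f(t,x)-f(s,y)|:\ |x-y|\le r,\ |t-s|\le r^2\},
\]
and we write $\osc_r(f;t)=\osc_r(f(\cdot\wedge t))$.

Let $S_r$ be convolution with $\varphi_r=r^{-d}\varphi(\cdot/r)$, where $0\le\varphi\in C_c^\infty(B_1)$ has integral one. Let $M_rf(x)$ be the root mean square of $f$ over $B_r(x)$. For $0<r\le r'<1/2$ we have
\begin{equation}\label{elem}
\begin{gathered}
\|f-S_rf\|_q\le r\|\nabla f\|_q,\qquad |S_rf|\le CM_rf,\qquad M_rf\le(r'/r)^{d/2}M_{r'}f,\\
\|M_rf\|_p\le\|f\|_p,\qquad \|M_rf\|_p\le C\|M_{r/4}f\|_p .
\end{gathered}
\end{equation}
The last two bounds follow from Jensen's inequality and a covering argument.

\subsection{Parabolic tensors and the heat equation}
A tensor $A=(A^{ij})_{i,j\le d}$ with $A^{ij}\in\R^{m\times m}$ defines the operator $\Div(A\nabla u)=\sum\partial_i(A^{ij}\partial_ju)$. We write $|A|$ for its operator norm on $\R^{m\times d}$. For $\Lambda\ge1$, let $\cP(\Lambda)$ be the set of tensors with $|A|\le\Lambda$ for which there is a symmetric matrix $H$ with $\Lambda^{-1}\le H\le\Lambda$ and
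\begin{equation}\label{LH}
\sum_{i,j}\xi_i\xi_j\,HA^{ij}\eta\cdot\eta\ge\Lambda^{-1}|\xi|^2|\eta|^2\qquad(\xi\in\R^d,\ \eta\in\R^m).
\end{equation}
For $H=I$ this is the Legendre--Hadamard condition. The set of admissible pairs $(A,H)$ is compact, so $H$ can be chosen as a Borel function of $A$.

We use two known estimates. The first is deterministic maximal regularity for constant coefficients (see \cite[Chapter 6]{PS}). If $A\in\cP(\Lambda)$ and $\partial_ty=\Div(A\nabla y+F)+f$ with $y(0)=0$, then in $L^p((0,h^2)\times\T^d)$
\begin{equation}\label{detMR}
\|\nabla y\|\le C(d,m,p,\Lambda)\big(\|F\|+h\|f\|\big).
\end{equation}
The second is stochastic maximal regularity for the heat equation (see \cite{Kry} and \cite[Theorems 1.1 and 1.2]{NVW}). The powers of $\nu$ come from rescaling time.

\begin{Theorem}\label{thm:heat}
There is $C_0=C_0(d,m,p)\ge1$ with the following property. Let $\nu>0$, $T\le\infty$ and $z_0\in E_p$. Let $F,g$ be progressive with $\tn F_T+\tn g_T<\infty$ and $\int g_n\,dx=0$. Then the solution of $dz=\Div(\nu\nabla z+F)dt+\sum g_nd\beta_n$, $z(0)=z_0$, lies in $\cE_T$, and
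\[
\tn{\nabla z}_T+\nu^{-1/p}\Big(\E\sup_{t\le T}\|z\|_{E_p}^p\Big)^{1/p}\le C_0\big(\nu^{-1/p}\|z_0\|_{E_p}+\nu^{-1}\tn F_T+\nu^{-1/2}\tn g_T\big).
\]
The bound for $\nabla z$ also holds without the condition on the mean of $g$.
\end{Theorem}

\subsection{Transport noise}
We fix $\kappa\ge1$. A noise has \emph{scale} $\eps\in(0,1/4]$ if the vector fields $b_n$ on $\T^d$ satisfy the following conditions.
\begin{itemize}
\item[{[N1]}] $\Div b_n=0$ and $\sum_nb_n\otimes b_n=2I$.
\item[{[N2]}] $\big(\sum_n|b_n(x)-b_n(y)|^2\big)^{1/2}\le\kappa|x-y|/\eps$.
\item[{[N3]}] $\sum_n\big(\int b_n\cdot\phi\,dx\big)^2\le\kappa\,\eps^d\|\phi\|_2^2$ for all $\phi\in L^2(\T^d;\R^d)$.
\end{itemize}
By [N1], the It\^o correction in (QS) is $\mu\Delta u$. We always understand (QS) in this It\^o form.

The standard example is the shell noise of \cite{Gal,FL}. Let $Z_N=\{k\in\mathbb Z^d:N\le|k|\le2N\}$, and for $k\in Z_N$ let $(e_{k,j})_{j<d}$ be an orthonormal basis of $k^\perp$. Take the fields
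\[
c_Ne_{k,j}\cos(2\pi k\cdot x),\qquad c_Ne_{k,j}\sin(2\pi k\cdot x),\qquad c_N^2=\frac{2d}{(d-1)\,\#Z_N}.
\]
The symmetry of $Z_N$ gives [N1], differentiation gives [N2], and Plancherel's theorem gives [N3]. Here $\eps=1/N$ and $\kappa=\kappa(d)$.

\section{Maximal $L^p$-regularity uniformly in the noise}

This section deals with the linear system
\[
(\mathrm{LS})\quad du=\Div\big((\mu+A)\nabla u+F\big)dt+\sum_n\big(\sqrt\mu\,b_n\cdot\nabla u+g_n\big)d\beta_n,\qquad u(0)=u_0,
\]
under [N1]--[N3] and the following hypotheses.
\begin{itemize}
\item[{[S1]}] $A=A(t,x)$ is adapted, continuous in $(t,x)$, and takes values in $\cP(\Lambda)$.
\item[{[S2]}] $u_0\in E_p$. The data $F,g$ are progressive, $\tn F_\infty+\tn g_\infty<\infty$, and $\int g_n\,dx=0$.
\end{itemize}
A \emph{solution on $[0,\sigma]$}, for a stopping time $\sigma$, is an adapted process whose paths lie in
\[
C([0,\sigma\wedge T];E_p)\cap L^p(0,\sigma\wedge T;W^{1,p})\qquad\text{for all }T<\infty
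\]
and which satisfies the integrated equation in the sense of distributions in $x$. We use the same notion for (QS). Unless stated otherwise, constants in this section and the next depend only on $d,m,p,\Lambda,\kappa,\mu$. In particular, they do not depend on $\eps$.

\begin{Theorem}\label{thm:lin}
Let $\mu\ge\mu_0:=2C_0\Lambda$. There are $\lambda_0,\eps_0,C>0$ such that the following holds if $\eps\le\eps_0$ and $\osc_\eps(A)\le\lambda_0$ almost surely. The system {\rm(LS)} has a solution $u\in\cE_\infty$, and for $0<r\le1/4$
\begin{equation}\label{MR}
\|u\|_{\cE_\infty}+r^{-\alpha}\big(\E\osc_r(u)^p\big)^{1/p}\le C\big(\|u_0\|_{E_p}+\tn F_\infty+\tn g_\infty\big).
\end{equation}
Every solution on a random interval $[0,\sigma]$ coincides there with $u$.
\end{Theorem}

We start with the smallest scales. The next two lemmas follow a known pattern (see \cite{Kry,AV2}). We prove them because the dependence of the constants matters.

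\begin{Lemma}\label{lem:frozen}
Let $I=[s,s+h^2]$ and let $A_0$ be an $\cF_s$-measurable element of $\cP(\Lambda)$. Let $\bar b_n\in\R^d$ satisfy $\sum\bar b_n\otimes\bar b_n=2\nu I$ with $0\le\nu\le\mu$. Suppose that $U(s)=0$ and
\[
dU=\big[\Div((\nu+A_0)\nabla U+F)+f\big]dt+\sum_n(\bar b_n\cdot\nabla U+g_n)d\beta_n .
\]
Then $\|\nabla U\|\le C(\|F\|+h\|f\|+\|g\|)$ in $L^p(\Omega\times I\times\T^d)$.
\end{Lemma}

\begin{proof}
Let $X_t=\sum\bar b_n(\beta_n(t)-\beta_n(s))$, and let a tilde denote evaluation at $(t,x-X_t)$. It\^o's product rule for the Fourier coefficients gives
\[
d\tilde U=\Big[\Div\Big(A_0\nabla\tilde U+\tilde F-\sum_n\tilde g_n\otimes\bar b_n\Big)+\tilde f\Big]dt+\sum_n\tilde g_nd\beta_n .
\]
Let $dz=\Delta z\,dt+\sum\tilde g_nd\beta_n$ with $z(s)=0$. Theorem \ref{thm:heat} bounds $\nabla z$. The difference $\tilde U-z$ solves a deterministic system on each path, with the additional flux $(A_0-1)\nabla z$. We apply \eqref{detMR} to it. Translations preserve all the norms involved.
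\end{proof}

\begin{Lemma}\label{lem:small}
There are $\lambda_1,C>0$ such that the following holds if $\osc_\eps(A)\le\lambda_1$ and $T<\infty$. The system {\rm(LS)} has a solution $u\in\cE_T$, and every solution on a random interval $[0,\sigma]\subset[0,T]$ coincides there with $u$. If $u_0=0$, then
\begin{equation}\label{small}
\tn{\nabla u}_T\le C\big(\eps^{-1}\tn u_T+\tn F_T+\tn g_T\big).
\end{equation}
\end{Lemma}

\begin{proof}
By subtracting $e^{\mu t\Delta}u_0$ we may assume $u_0=0$. We first prove \eqref{small} for any solution in $\cE_T$, with $\mu$ in (LS) replaced by an arbitrary $\nu\in[0,\mu]$.

Fix $\zeta_0\in C_c^\infty((0,1)\times B_1)$ with $0\le\zeta_0\le1$ and $\zeta_0=1$ on $[\frac14,\frac34]\times B_{1/2}$. For $s>-h^2$ and $x\in\T^d$ put
\begin{equation}\label{zeta}
\zeta(t,y)=\zeta_0\Big(\frac{t-s}{h^2},\frac{y-x}{r}\Big),\qquad A_0=A(s\vee0,x).
\end{equation}
Take $r=\delta\eps$ and $h=\delta r$ with $\delta\in(0,1)$, and let $\bar b_n=\sqrt\nu\,b_n(x)$. Then $U=\zeta u$ solves the system of Lemma \ref{lem:frozen}, starting at $s\vee0$, with the data
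\begin{align*}
F'&=\zeta F+\zeta(A-A_0)\nabla u-(\nu+A_0)(u\otimes\nabla\zeta),\\
f'&=u\,\partial_t\zeta-\big((\nu+A)\nabla u+F\big)\nabla\zeta,\\
g_n'&=\zeta g_n+\zeta(\sqrt\nu\,b_n-\bar b_n)\cdot\nabla u-(\bar b_n\cdot\nabla\zeta)u .
\end{align*}
Let $Q=(s,s+h^2)\times B_r(x)$. By [N2] and $h/r=\delta$, we obtain
\[
\tn{\zeta\nabla u}_T\le C(\lambda_1+\delta)\tn{\ind_Q\nabla u}_T+C\big(h^{-1}\tn{\ind_Qu}_T+\tn{\ind_QF}_T+\tn{\ind_Qg}_T\big).
\]
We take $p$-th powers, integrate over $(s,x)$ and divide by $h^2r^d$. For small $\lambda_1$ and $\delta$, the first term on the right can be absorbed. This proves \eqref{small}.

By Theorem \ref{thm:heat} with diffusivity one and \eqref{small},
\[
\|u\|_{\cE_t}^p\le C\Big(\eps^{-p}\int_0^t\|u\|_{\cE_s}^p\,ds+\tn F_T^p+\tn g_T^p\Big),\qquad t\le T.
\]
Gronwall's lemma gives an a priori bound in $\cE_T$, which depends on $\eps$ and $T$. It holds uniformly for the pairs $((1-\theta)I+\theta A,\ \nu=\theta^2\mu)$ with $\theta\in[0,1]$, because these tensors satisfy \eqref{LH} with the same $H$. The method of continuity now gives existence and uniqueness in $\cE_T$.

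This method builds the solution operator from that of the heat equation by finitely many Neumann series. Hence data that vanish on $[0,\sigma]$ produce a solution that vanishes on $[0,\sigma]$. Finally, let $u'$ be a solution on $[0,\sigma]$. After further stopping we may assume $\tn{\nabla u'}_\sigma<\infty$. Continue $u'$ beyond $\sigma$ by the heat flow. By Theorem \ref{thm:heat} the result lies in $\cE_T$, and it solves (LS) with data equal to $F,g$ on $[0,\sigma]$. Therefore $u'=u$ on $[0,\sigma]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lin}]
Let $\osc_\eps(A)\le\lambda\le\lambda_1$. In view of Lemma \ref{lem:small}, it suffices to prove the estimate on $[0,T]$ with constants independent of $T$. We drop the index $T$. Subtracting $e^{\mu t\Delta}u_0$ changes $F$ and $g$ by terms of norm at most $C\|u_0\|_{E_p}$. So in Steps 1--4 we assume $u_0=0$.

We shall choose integers $L\ge2$ and $K\ge2$ and then $\lambda$, in this order. The constants $C$ and $c$ do not depend on these three numbers. Put $\rho=K\eps$ and $R=L\rho$. We require $R\le1/8$, which determines $\eps_0$. With $S=S_\rho$, define
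\[
v=Su,\qquad w=u-v,\qquad \Gamma_n=S(b_n\cdot\nabla u).
\]
Then
\begin{align}
dv&=\Div\big((\mu+A)\nabla v+F^1\big)dt+\sum_n(\sqrt\mu\,\Gamma_n+Sg_n)d\beta_n,\label{eqv}\\
dw&=\Div\big((\mu+A)\nabla w+F-F^1\big)dt+\sum_n(\sqrt\mu\,b_n\cdot\nabla w+g^1_n)d\beta_n,\label{eqw}
\end{align}
where
\[
F^1=SF+S(A\nabla u)-A\nabla v,\qquad g_n^1=\sqrt\mu\,(b_n\cdot\nabla v-\Gamma_n)+g_n-Sg_n .
\]
We abbreviate
\[
V=\tn{\nabla v},\qquad W=\rho^{-1}\tn{M_Rw},\qquad \cD=\tn F+\tn g+(KL)^2\lambda\tn{\nabla u}.
\]
All three are finite. Chaining gives $\osc_R(A)\le(KL)^2\lambda$ and $|S(A\nabla u)-A\nabla v|\le K\lambda\,S|\nabla u|$. Hence
\begin{equation}\label{data}
\tn{F^1}\le\cD,\qquad\tn{g^1}\le C(V+\tn\Gamma+\cD).
\end{equation}

\emph{Step 1: the noise is weak on scale $\rho$.} Since $\Div b_n=0$, for every $a\in\R^m$
\[
\Gamma_n(x)=\int b_n(y)\cdot\nabla\varphi_\rho(x-y)\,(u(y)-a)\,dy .
\]
Condition [N3] therefore yields
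\begin{equation}\label{Gamma}
|\Gamma(x)|\le CK^{-d/2}\rho^{-1}M_\rho(u-a)(x).
\end{equation}
Let $a$ be the mean of $v$ over $B_\rho(x)$. By Poincar\'e's inequality, $M_\rho(u-a)\le M_\rho w+C\rho M_\rho\nabla v$ at $x$. With \eqref{elem} we get
\begin{equation}\label{s1}
\tn\Gamma\le C(L/K)^{d/2}(V+W).
\end{equation}

\emph{Step 2: large scales.} We apply Theorem \ref{thm:heat} to \eqref{eqv} with $\nu=\mu$. The flux $A\nabla v$ contributes at most $C_0\Lambda\mu^{-1}V\le V/2$. Thus
\begin{equation}\label{s2}
V\le C(\tn\Gamma+\cD).
\end{equation}

\emph{Step 3: intermediate scales.} Take $\zeta$ and $A_0$ as in \eqref{zeta}, now with $h=r=R$. Let $H$ be an $\cF_{s\vee0}$-measurable matrix satisfying \eqref{LH} for $A_0$, and write $|\eta|_H^2=H\eta\cdot\eta$. Put
\[
U=\zeta w,\qquad e=\int|U|_H^2\,dx,\qquad F^2=F-F^1+(A-A_0)\nabla w,
\]
\[
Y=R^{-1}\|w\|_{L^2(B_{2R}(x))}+\|\nabla v\|_{L^2(B_{2R}(x))}+\|F^2\|_{L^2(B_R(x))}+\|g^1\|_{L^2(B_R(x))}.
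\]
It\^o's formula and \eqref{eqw} give
\begin{align*}
de=\Big[&2\int\zeta\,\partial_t\zeta\,|w|_H^2-2\int H\big((\mu+A_0)\nabla w+F^2\big):\nabla(\zeta^2w)\\
&+\sum_n\int\zeta^2|\sqrt\mu\,b_n\cdot\nabla w+g_n^1|_H^2\Big]dt+d\mathcal M,
\end{align*}
where $d\mathcal M=2\sum_n\int\zeta^2Hw\cdot(\sqrt\mu\,b_n\cdot\nabla w+g^1_n)\,dx\,d\beta_n$.

By [N1], the two terms $\pm2\mu\int\zeta^2|\nabla w|_H^2$ cancel. In the other terms we substitute
\[
\zeta\nabla w=\nabla U-w\otimes\nabla\zeta,\qquad \nabla(\zeta^2w)=\zeta(\nabla U+w\otimes\nabla\zeta).
\]
By \eqref{LH} and Plancherel's theorem, $\int HA_0\nabla U:\nabla U\ge\Lambda^{-1}\|\nabla U\|_2^2$. Young's inequality then bounds the drift of $e$ by $-c\|\nabla U\|_2^2+CY^2$. Moreover,
\[
\int\zeta^2Hw\cdot(b_n\cdot\nabla w)=-\int\zeta\,(b_n\cdot\nabla\zeta)\,|w|_H^2,
\]
so $d[\mathcal M]\le CeY^2dt$.

Next we use that $w$ has little low-frequency content. Since $Sw=v-Sv$, we have
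\[
SU=\zeta(v-Sv)+\big(S(\zeta w)-\zeta Sw\big).
\]
The first term has $L^2$-norm at most $\rho\|\nabla v\|_{L^2(B_{2R}(x))}$. The second has $L^2$-norm at most $C\rho R^{-1}\|w\|_{L^2(B_{2R}(x))}$. Hence
\[
\|U\|_2\le\|U-SU\|_2+\|SU\|_2\le\rho\|\nabla U\|_2+C\rho Y,
\]
and the drift of $e$ is at most $-c\rho^{-2}e+CY^2$.

By It\^o's formula and Young's inequality, the drift of $e^{p/2}$ is then at most
\[
-c\rho^{-2}e^{p/2}+C\rho^{p-2}Y^p .
\]
We have $e(s\vee0)=0$. After localising the martingale, we obtain
\[
\E\int_Ie^{p/2}dt\le C\rho^p\,\E\int_IY^pdt,\qquad I=[s,s+R^2]\cap[0,T].
\]
We integrate over $(s,x)$ and divide by $R^{2+dp/2}$. Using \eqref{elem}, \eqref{data} and $\|\nabla w\|_p\le2\|\nabla u\|_p$, we arrive at
\[
\rho^{-1}\tn{M_{R/2}w}\le CL^{-1}\rho^{-1}\tn{M_{2R}w}+C(V+\tn\Gamma+\cD).
\]
By \eqref{elem}, the first term on the right is absorbed if $L$ is large. We fix such an $L$ and conclude
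\begin{equation}\label{s3}
W\le C(V+\tn\Gamma+\cD).
\end{equation}
Now we fix $K$ so large that \eqref{s1}, \eqref{s2} and \eqref{s3} imply $V+W+\tn\Gamma\le C\cD$.

\emph{Step 4: small scales.} Applying \eqref{small} to \eqref{eqw} gives $\tn{\nabla w}\le C(\eps^{-1}\tn w+\cD)$. For $\delta\in(0,1)$, we split $w=(w-S_{\delta\eps}w)+S_{\delta\eps}w$ and use \eqref{elem}:
\[
\eps^{-1}\tn w\le\delta\tn{\nabla w}+CK(KL/\delta)^{d/2}W .
\]
Choosing $\delta$ small, we get $\tn{\nabla u}\le C'\cD$. Here $C'$ depends on $K$ and $L$ but not on $\lambda$. If $\lambda_0\le\lambda_1$ satisfies $C'(KL)^2\lambda_0\le1/2$, it follows that $\tn{\nabla u}\le2C'(\tn F+\tn g)$.

\emph{Step 5: the remaining norms.} We return to general $u_0$ and write $du=\Div\Psi\,dt+\sum\Xi_nd\beta_n$. We have shown that $\tn\Psi+\tn\Xi$ is bounded by the right side of \eqref{MR}. By Theorem \ref{thm:heat}, the same is true for $\|u\|_{\cE_T}$.

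With $I_j=[jr^2,(j+1)r^2]\cap[0,T]$, we have
\[
\osc_r(u)\le Cr^\alpha\sup_t\|u(t)\|_{C^\alpha}+4\sup_j\sup_{t\in I_j}\|S_r(u(t)-u(jr^2))\|_\infty .
\]
We use the bounds $\|S_rf\|_\infty+r\|S_r\Div f\|_\infty\le Cr^{-d/p}\|f\|_p$, H\"older's inequality in time, and the Burkholder--Davis--Gundy inequality for each $x$. They give
\[
\E\sup_{t\in I_j}\|S_r(u(t)-u(jr^2))\|_\infty^p\le Cr^{p-d-2}\,\E\int_{I_j}\big(\|\Psi\|_p^p+\|\Xi\|_p^p\big)dt .
\]
Summing over $j$ completes the proof of \eqref{MR}.
\end{proof}

We record two consequences. In both, the assumptions of Theorem \ref{thm:lin} are in force.

\begin{Lemma}\label{lem:gron}
Let $u$ solve {\rm(LS)} on $[0,\sigma]$, where instead of $\tn F_\infty<\infty$ we assume $\|F(t)\|_p\le\phi(t)\|u(t)\|_\infty$. Suppose that $\phi$ is progressive and $\int_0^\sigma\phi^pdt\le M$ almost surely. Then $\|u\|_{\cE_\sigma}\le C_M(\|u_0\|_{E_p}+\tn g_\sigma)$.
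\end{Lemma}

\begin{proof}
By stopping and monotone convergence we may assume that $\|u\|_\infty$ is bounded. Then $\|u\|_{\cE_\sigma}<\infty$ by \eqref{MR}. Let $\eta_j=\inf\{t:\int_0^t\phi^p\ge j\delta^p\}\wedge\sigma$ and $X_j=\|u\|_{\cE_{\eta_j}}$. Applying \eqref{MR} to the data stopped at $\eta_j$ gives
\[
X_j\le C\big(\|u_0\|_{E_p}+\tn g_\sigma+M^{1/p}X_{j-1}+\delta X_j\big).
\]
Choose $\delta$ with $C\delta\le1/2$ and iterate until $j\delta^p>M$.
\end{proof}

\begin{Proposition}\label{prop:heat}
Let $F=g=0$ and $\osc_\eps(A)\le\lambda\le\lambda_0$. For every $K\in\mathbb N$ with $K\eps\le1/4$,
\[
\Big(\E\sup_t\|u(t)-e^{\mu t\Delta}u_0\|_\infty^p\Big)^{1/p}\le\Big(\frac{C_1\Lambda}{\mu}+C\big(K\lambda+K^{-d/2}+(K\eps)^\alpha\big)\Big)\|u_0\|_{E_p},
\]
where $C_1$ depends only on $d,m,p$.
\end{Proposition}

\begin{proof}
We use $S$, $v$, $F^1$ and $\Gamma$ from the proof of Theorem \ref{thm:lin}, with the present $K$. By \eqref{Gamma}, Poincar\'e's inequality and \eqref{MR},
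\[
\tn{F^1}_\infty+\tn\Gamma_\infty\le C(K\lambda+K^{-d/2})\|u_0\|_{E_p}.
\]
By \eqref{eqv}, $z=v-e^{\mu t\Delta}Su_0$ solves the heat equation with diffusivity $\mu$ and zero initial value. Its flux is $A\nabla z+A\nabla e^{\mu t\Delta}Su_0+F^1$ and its noise is $\sqrt\mu\,\Gamma$. We apply Theorem \ref{thm:heat} to $z$ and to $e^{\mu t\Delta}Su_0$, and absorb $A\nabla z$. This yields
\[
\Big(\E\sup_t\|z\|_{E_p}^p\Big)^{1/p}\le\big(C_0^2\Lambda\mu^{-1}+C(K\lambda+K^{-d/2})\big)\|u_0\|_{E_p}.
\]
It remains to apply $\|f-Sf\|_\infty\le C(K\eps)^\alpha\|f\|_{E_p}$ to $u(t)$ and to $u_0$.
\end{proof}

\section{Quasilinear parabolic systems}

\subsection{Globally Lipschitz coefficients}
We study (QS) under [N1]--[N3] and the following hypotheses.
\begin{itemize}
\item[{[Q1]}] $A:\R^m\to\cP(\Lambda)$ is Lipschitz continuous with constant $L_A>0$.
\item[{[Q2]}] $u_0\in E_p$.
\end{itemize}

\begin{Theorem}\label{thm:main}
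Let $\mu\ge\mu_0$ and $\eps\le\eps_0$, as in Theorem \ref{thm:lin}. There are a stopping time $\sigma$ with values in $[0,\infty]$ and a solution $u$ of {\rm(QS)} on $[0,\sigma]$ with the following properties.
\begin{itemize}
\item[a)] $\PP(\sigma<\infty)\le C\,(L_A\|u_0\|_{E_p})^p\,\eps^{p-d-2}$.
\item[b)] $\|u\|_{\cE_\sigma}\le C\|u_0\|_{E_p}$. Almost surely on $\{\sigma=\infty\}$, $u(t)$ converges uniformly to $\int u_0\,dx$ as $t\to\infty$.
\item[c)] Every solution on a random interval $[0,\sigma']$ coincides with $u$ on $[0,\sigma\wedge\sigma']$.
\item[d)] If $A$, $b_n$ and $u_0$ are smooth, then almost surely all spatial derivatives of $u$ are bounded on $[0,\sigma]\times\T^d$.
\end{itemize}
\end{Theorem}

The proof uses Hornung's cut-off. Let $\Phi(t)=\min\{1,(2-t)_+\}$ and $\delta>0$. For a stopping time $\tau$, an $\cF_\tau$-measurable $y\in E_p$ and $t\ge\tau$, put
\begin{align*}
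N(v;t)&=\sup_{\tau\le s\le t}\|v(s)-y\|_\infty+\|\nabla v\|_{L^p((\tau,t)\times\T^d)},\\
Q(v)(t)&=\Phi\big(N(v;t)/\delta\big)\big(A(v(t))-A(y)\big)\nabla v(t).
\end{align*}
For $t<\tau$ we set $Q(v)(t)=0$. The next lemma is the cut-off estimate of \cite[Section 4]{Hor} in our spaces.

\begin{Lemma}\label{lem:cut}
For $v,v'\in\cE_\infty$ we have $\tn{Q(v)}_\infty\le4L_A\delta^2$ and
\[
\tn{Q(v)-Q(v')}_\infty\le CL_A\delta\,\|v-v'\|_{\cE_\infty}.
\]
\end{Lemma}

\begin{proof}
We argue on each path. Since $Q(v)$ vanishes once $N(v;t)\ge2\delta$, the first bound is immediate. By symmetry we may assume that $N(v';\cdot)$ reaches $2\delta$ no later than $N(v;\cdot)$. Denote the two cut-off factors by $\Phi_v$ and $\Phi_{v'}$. Then
\begin{align*}
Q(v)-Q(v')={}&(\Phi_v-\Phi_{v'})(A(v)-A(y))\nabla v+\Phi_{v'}(A(v)-A(v'))\nabla v\\
&+\Phi_{v'}(A(v')-A(y))\nabla(v-v').
\end{align*}
Let $\varrho=\sup_t\|v-v'\|_\infty+\|\nabla(v-v')\|_{L^p(\R_+\times\T^d)}$, so that $|\Phi_v-\Phi_{v'}|\le\varrho/\delta$. The first term has $L^p$-norm at most $4L_A\delta\varrho$. The other two together have norm at most $2L_A\delta\varrho$.
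\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $\lambda\in(0,\lambda_0]$. We prove a) in the form
\begin{equation}\label{prob}
\PP(\sigma<\infty)\le C\,(L_A\|u_0\|_{E_p}/\lambda)^p\,\eps^{p-d-2},
\end{equation}
with $C$ independent of $\lambda$. If $\osc_\eps(u_0)\ge\lambda/L_A$, the right side is at least one for a suitable $C$, and we take $\sigma=0$. From now on we assume the opposite inequality.

\emph{Step 1: the iteration.} Put $\tau_0=0$. Suppose that $u$ solves (QS) on $[0,\tau_k]$ and that $\osc_\eps(u;\tau_k)\le\lambda/L_A$. The frozen coefficient
\[
A_k(t,x)=A(u(t\wedge\tau_k,x))
\]
then satisfies [S1] and $\osc_\eps(A_k)\le\lambda$. Define $N_k$ and $Q_k$ as above, with $\tau=\tau_k$ and $y=u(\tau_k)$.

To each $v\in\cE_\infty$ we assign the solution of (LS) with coefficient $A_k$, initial value $u_0$, $F=Q_k(v)$ and $g=0$. By Theorem \ref{thm:lin} and Lemma \ref{lem:cut}, this map is a contraction for a small $\delta$ that does not depend on $k$. Let $v_k$ be its fixed point. On $[0,\tau_k]$, both $v_k$ and $u$ solve (LS) with coefficient $A_k$ and $F=g=0$, so they agree there. Define
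\[
\tau_{k+1}=\inf\big\{t\ge\tau_k:\ N_k(v_k;t)\ge\delta\ \text{ or }\ \osc_\eps(v_k;t)\ge\lambda/L_A\big\}.
\]
Both quantities are adapted and continuous in $t$, so $\tau_{k+1}$ is a stopping time. The cut-off factor equals one on $[\tau_k,\tau_{k+1}]$. Hence $u:=v_k$ solves (QS) on $[0,\tau_{k+1}]$, and the oscillation bound persists. Let $\sigma=\lim_k\tau_k$.

\emph{Step 2: the blow-up alternative.} On $[0,\tau_k]$, $u$ solves (LS) with coefficient $A_k$ and $F=g=0$. By \eqref{MR} and monotone convergence, we have on $[0,\sigma)$
\begin{equation}\label{apriori}
\|u\|_{\cE_\sigma}+r^{-\alpha}\big(\E\osc_r(u;\sigma)^p\big)^{1/p}\le C\|u_0\|_{E_p},\qquad0<r\le1/4 .
\end{equation}
In particular, almost surely $u$ is uniformly continuous on $[0,\sigma)\times\T^d$ and $\nabla u\in L^p((0,\sigma)\times\T^d)$.

On $\{\sigma<\infty\}$ it follows that $N_k(u;\tau_{k+1})\to0$. For large $k$, the time $\tau_{k+1}$ is therefore determined by the second condition in its definition. From then on the sequence is constant. So on this event $u$ is a solution on the closed interval $[0,\sigma]$, and $\osc_\eps(u;\sigma)\ge\lambda/L_A$. Chebyshev's inequality and \eqref{apriori} with $r=\eps$ give \eqref{prob}.

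The mean of $u$ is conserved, and $\|u-\int u_0\,dx\|_\infty\le C\|\nabla u\|_p$. On $\{\sigma=\infty\}$ the left side is thus uniformly continuous in time and lies in $L^p(0,\infty)$. It therefore tends to zero, which proves b).

\emph{Step 3: uniqueness.} Let $A_*=A(u(\cdot\wedge\sigma))$, and let $u'$ be a solution on $[0,\sigma']$. On $[0,\sigma\wedge\sigma']$, the difference $u-u'$ solves (LS) with coefficient $A_*$, zero initial value, $g=0$ and
\[
F=(A(u)-A(u'))\nabla u'.
\]
We stop when $\int_0^t\|\nabla u'\|_p^p$ reaches an arbitrary level. Lemma \ref{lem:gron} with $\phi=L_A\|\nabla u'\|_p$ then gives c).

\emph{Step 4: smoothness.} We show by induction on $k$ that almost surely
\[
u\in L^\infty(0,\sigma;C^{k-1})\qquad\text{and}\qquad\nabla u\in L^p(0,\sigma;W^{k-1,p}).
\]
For $k=1$ this is b). Let $D_h$ be a spatial difference quotient. Then $D_hu$ solves (LS) with coefficient $A_*$ and
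\[
F=D_h[A(u)]\,\nabla u(\cdot+h),\qquad g_n=\sqrt\mu\,D_hb_n\cdot\nabla u(\cdot+h).
\]
Here $g_n$ has mean zero and $\|F\|_p\le L_A\|\nabla u\|_p\|D_hu\|_\infty$. After stopping as in Step 3, Lemma \ref{lem:gron} bounds $D_hu$ uniformly in $h$. Fatou's lemma gives the case $k=2$.

Suppose that the claim holds for some $k\ge2$, and let $\partial^\iota$ be a derivative of order $k-1$. Then $D_h\partial^\iota u$ solves (LS) with coefficient $A_*$ and
\begin{align*}
F&=D_h\partial^\iota(A(u)\nabla u)-A(u)\nabla D_h\partial^\iota u,\\
g_n&=\sqrt\mu\,\big(D_h\partial^\iota(b_n\cdot\nabla u)-b_n\cdot\nabla D_h\partial^\iota u\big).
\end{align*}
By the Leibniz rule, these data are sums of products of derivatives of $u$ of order at most $k$, and each product has at most one factor of order $k$. The induction hypothesis bounds them in $L^p$, uniformly in $h$. We stop when the norms in that hypothesis reach an arbitrary level, and apply \eqref{MR} and Fatou's lemma. This gives the claim for $k+1$.
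\end{proof}

\subsection{Locally Lipschitz coefficients}
In applications, the coefficients are often unbounded or parabolic only on part of $\R^m$. We therefore replace [Q1] by the following hypothesis.
\begin{itemize}
\item[{[Q1*]}] $A$ is locally Lipschitz on an open set $\mathcal O\subset\R^m$, and it maps each compact subset of $\mathcal O$ into some $\cP(\Lambda)$.
\end{itemize}

\begin{Theorem}\label{thm:loc}
Assume {\rm[Q1*]}. Let $\mathcal K\subset\mathcal O$ be compact and convex, and let $M,\eta>0$. For every sufficiently large $\mu$ there is $\eps_1>0$ with the following property. If $\eps\le\eps_1$, $u_0$ takes values in $\mathcal K$ and $\|u_0\|_{E_p}\le M$, then {\rm(QS)} has an $\mathcal O$-valued solution on a random interval $[0,\sigma]$ with $\PP(\sigma<\infty)\le\eta$. This solution has the properties b)--d) of Theorem \ref{thm:main}.
\end{Theorem}

\begin{proof}
Choose $\delta>0$ such that the closed $2\delta$-neighbourhood $\mathcal K'$ of $\mathcal K$ lies in $\mathcal O$. Let $\Pi$ be the nearest point projection onto $\mathcal K'$. Then $A\circ\Pi$ satisfies [Q1] for some $\Lambda$ and $L_A$. We construct its solution $u$ as above, with a parameter $\lambda\le\lambda_0$.

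Up to its stopping time, $u$ solves (LS) with $F=g=0$ and a coefficient of oscillation at most $\lambda$. So Proposition \ref{prop:heat} applies. We choose $\mu$ large, then $K$ large, then $\lambda$ small, and finally $\eps_1$ small. In this way we make the probability that $\|u(t)-e^{\mu t\Delta}u_0\|_\infty$ ever reaches $\delta$ at most $\eta/2$, and the right side of \eqref{prob} at most $\eta/2$.

We stop $u$ additionally when this distance reaches $\delta$. By convexity, $e^{\mu t\Delta}u_0$ takes values in $\mathcal K$. So $u$ stays in the interior of $\mathcal K'$, where $A\circ\Pi=A$. Properties b)--d) carry over, since they only involve $A$ near the range of $u$.
\end{proof}

\section{Linear systems with measurable coefficients}\label{sec:meas}

We now consider the linear system of \cite{BF},
\begin{equation}\label{meas}
du=\Div(A(t,x)\nabla u)\,dt+\sqrt{2\mu}\,\sum_{j=1}^d\partial_ju\circ d\beta_j,\qquad u(0)=u_0\in L^2(\T^d;\R^m),
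\end{equation}
under the following hypothesis.
\begin{itemize}
\item[{[M]}] $A$ is deterministic and measurable, $|A|\le\Lambda$, and $A\xi:\xi\ge\Lambda^{-1}|\xi|^2$ for all $\xi\in\R^{m\times d}$.
\end{itemize}
Let $X=\sqrt{2\mu}\,(\beta_1,\dots,\beta_d)$. As in Lemma \ref{lem:frozen}, the variational solution of \eqref{meas} is $u(t,x)=v(t,x+X_t)$, where $v$ is the weak solution of
\begin{equation}\label{shift}
\partial_tv=\Div(\tilde A\nabla v),\qquad\tilde A(t,x)=A(t,x-X_t),\qquad v(0)=u_0 .
\end{equation}

\begin{Theorem}\label{thm:meas}
For every $\gamma\in(0,1)$ there is $\mu_1=\mu_1(d,m,\Lambda,\gamma)$ such that the following holds under {\rm[M]} if $\mu\ge\mu_1$. Almost surely, for all $u_0\in L^2$, the solution of \eqref{meas} is locally H\"older continuous on $(0,\infty)\times\T^d$ and belongs to $L^\infty_{\rm loc}(0,\infty;C^\gamma)$.
\end{Theorem}

Let $Q_r=(-r^2,0)\times B_r$. Let $\mathcal X(v;r)$ be the minimum, over $a\in\R^m$, of the mean of $|v-a|^2$ over $Q_r$. For $\delta\in(0,1/4)$ put $J=(-\frac12,-\delta)$. We call a tensor field $\tilde A$ on $Q_1$ \emph{$\delta$-flat} if there is $\chi$ with
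\[
\partial_t\chi-\Delta\chi=\nabla\tilde A\ \text{ in }J\times B_1,\qquad\|\chi\|_{L^2(J;H^1(B_1))}\le\delta .
\]
Here $\nabla\tilde A$ collects all first derivatives of all entries. We first show that flatness forces the decay of $\mathcal X$, and then that the noise produces flatness.

\begin{Lemma}\label{lem:decay}
For $\gamma'\in(0,1)$ there are $\theta,\delta\in(0,1/4)$, depending only on $d,m,\Lambda,\gamma'$, with the following property. If $\tilde A$ satisfies the bounds in {\rm[M]} and is $\delta$-flat, then every weak solution of $\partial_tv=\Div(\tilde A\nabla v)$ in $Q_1$ satisfies $\mathcal X(v;\theta)\le\theta^{2\gamma'}\mathcal X(v;1)$.
\end{Lemma}

\begin{proof}
Suppose first that the coefficients do not depend on $x$. We can then apply Caccioppoli's inequality to all spatial derivatives of a solution in $Q_{1/2}$. This bounds $\nabla v$ and $\partial_tv$ in $Q_{1/4}$, and gives
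\[
\mathcal X(v;\theta)\le C_*\theta^2\,|Q_1|^{-1}\|v\|_{L^2(Q_{1/2})}^2 .
\]
Fix $\theta$ with $C_*\theta^2<\theta^{2\gamma'}$.

If no $\delta$ works, there are $\delta_l\to0$, $\delta_l$-flat fields $A_l$ with functions $\chi_l$, and solutions $v_l$ with
\[
\|v_l\|_{L^2(Q_1)}^2=|Q_1|,\qquad\mathcal X(v_l;\theta)>\theta^{2\gamma'}.
\]
On $Q_{1/2}$, the $v_l$ are bounded in $L^2_tH^1_x$ and their time derivatives are bounded in $L^2_tH^{-1}_x$. Along a subsequence, $v_l\to v$ in $L^2(Q_{1/2})$ and $A_l\to\bar A$ weakly$^*$. The limit $\bar A$ satisfies the bounds in [M]. It does not depend on $x$, because $\chi_l\to0$.

For $\phi\in C_c^\infty(Q_{1/2};\R^m)$ and large $l$, we have, with summation over $i$ and $j$,
\[
\iint A_l^{ij}\partial_jv_l\cdot\partial_i\phi=-\iint A_l^{ij}v_l\cdot\partial_j\partial_i\phi-\big\langle\partial_jA_l^{ij},\partial_i\phi\otimes v_l\big\rangle .
\]
In the last term we insert $\partial_t\chi_l-\Delta\chi_l$. We move $\partial_t$ and one spatial derivative onto $\partial_i\phi\otimes v_l$. The bounds on $v_l$ show that this term is $O(\delta_l)$. The first term on the right converges to $-\iint\bar A^{ij}v\cdot\partial_j\partial_i\phi$.

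Hence $v$ solves the system with coefficient $\bar A(t)$ in $Q_{1/2}$. This gives $\theta^{2\gamma'}\le\mathcal X(v;\theta)\le C_*\theta^2$, a contradiction.
\end{proof}

\begin{Lemma}\label{lem:flat}
Let $\delta\in(0,1/4)$ and $q_0>0$. There is $\mu_1=\mu_1(d,m,\Lambda,\delta,q_0)$ such that the following holds for $\mu\ge\mu_1$. Let $A$ be a deterministic measurable field on $(-1,0)\times\R^d$ with $|A|\le\Lambda$. Let $X$ be a Brownian motion with generator $\mu\Delta$ and $X_{-1}=0$. Then $A(t,x-X_t)$ is $\delta$-flat on an event of probability at least $1-q_0$ that depends only on $X|_{[-1,-\delta]}$.
\end{Lemma}

\begin{proof}
Let $\Theta,\mu\ge1$ and $a=A\ind_{\{|x|\le2\Theta\sqrt\mu\}}$. Solve
\[
\partial_t\chi-\Delta\chi=\nabla[a(t,x-X_t)]\ \text{ on }J\times\R^d,\qquad\chi(-\tfrac12)=0 .
\]
Outside an event of probability $C\Theta^{-2}$, we have $\sup_{t\le-\delta}|X_t|\le\Theta\sqrt\mu$. In that case $a(t,x-X_t)=A(t,x-X_t)$ on $J\times B_1$.

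Write $\chi(t,x)=\chi^0(t,x-X_{-1/2})$. Then $\chi^0$ is independent of $X_{-1/2}$, and
\[
\hat\chi^0(t,\xi)=i\xi\otimes\int_{-1/2}^te^{-|\xi|^2(t-s)}\,e^{-i\xi\cdot(X_s-X_{-1/2})}\,\hat a(s,\xi)\,ds .
\]
We have $\E e^{i\xi\cdot(X_s-X_{s'})}=e^{-\mu|\xi|^2|s-s'|}$, and this kernel has integral $2/(\mu|\xi|^2)$. Young's convolution inequality gives
\[
\E|\hat\chi^0(t,\xi)|^2\le\frac2\mu\int_{-1/2}^te^{-2|\xi|^2(t-s)}|\hat a(s,\xi)|^2ds .
\]
We multiply by $1+|\xi|^2$ and integrate over $t$ and $\xi$, which yields
\[
\E\|\chi^0\|_{L^2(J;H^1(\R^d))}^2\le C\mu^{-1}\|a\|_{L^2}^2\le C\Theta^d\mu^{d/2-1}.
\]
The density of $X_{-1/2}$ is at most $C\mu^{-d/2}$. Hence $\E\|\chi\|_{L^2(J;H^1(B_1))}^2\le C\Theta^d/\mu$. So the event
\[
\Big\{\sup_{t\le-\delta}|X_t|\le\Theta\sqrt\mu,\ \ \|\chi\|_{L^2(J;H^1(B_1))}\le\delta\Big\}
\]
fails with probability at most $C\Theta^{-2}+C\Theta^d\delta^{-2}\mu^{-1}$. Choose first $\Theta$ and then $\mu_1$.
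\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:meas}]
Fix $\gamma'\in(\gamma,1)$ and take $\theta,\delta$ from Lemma \ref{lem:decay}. Choose integers $n_0$ and $P$ with
\[
\theta^{2n_0}\le\delta,\qquad 2(\gamma'-\gamma)P>d+3 .
\]
Let $\mu_1$ be given by Lemma \ref{lem:flat} for $q_0=\theta^{(d+4)Pn_0}$.

Fix $r_0\in(0,1/4)$ and put $r_k=\theta^kr_0$. Consider a point $z=(t_0,x_0)$ with $t_0\ge r_0^2$. Rescale \eqref{shift} from $z+Q_{r_k}$ to $Q_1$. By Brownian scaling, conditionally on $\cF_{t_0-r_k^2}$ the rescaled coefficient has the form considered in Lemma \ref{lem:flat}. Let $\Omega_k$ be the corresponding event. Then
\[
\PP(\Omega_k^c\mid\cF_{t_0-r_k^2})\le q_0,\qquad\Omega_k\in\cF_{t_0-\delta r_k^2}\subset\cF_{t_0-r_{k+n_0}^2}.
\]
Put $\xi_k=1$ on $\Omega_k$ and $\xi_k=\theta^{-d-4}$ on its complement. Let $\Pi_k(z)=\prod_{j<k}\xi_j$.

Write $\mathcal X_z$ for $\mathcal X$ centred at $z$. We use Lemma \ref{lem:decay} on $\Omega_k$, and the trivial bound $\mathcal X_z(v;r_{k+1})\le\theta^{-d-2}\mathcal X_z(v;r_k)$ otherwise. Together with $\|v(t)\|_2\le\|u_0\|_2$, this gives
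\begin{equation}\label{iter}
\mathcal X_z(v;r_k)\le C(r_0)\,\theta^{2\gamma'k}\,\Pi_k(z)\,\|u_0\|_2^2 .
\end{equation}

We have $\E(\xi_j^{Pn_0}\mid\cF_{t_0-r_j^2})\le2$. Split the product $\Pi_k(z)$ into the residue classes of $j$ modulo $n_0$. Apply H\"older's inequality across the classes, and condition successively within each class. The result is
\[
\E\,\Pi_k(z)^P\le2^k\le\theta^{-k}.
\]

Fix $T<\infty$. For each $k$, choose a grid $G_k$ of at most $C\theta^{-k(d+2)}$ points with time coordinate at least $r_0^2$, with the following property. Every cylinder $z'+Q_{r_k/2}$ with $z'\in[r_0^2,T]\times\T^d$ lies in $z+Q_{r_k}$ for some $z\in G_k$. By the choice of $P$,
\[
\E\sum_k\sum_{z\in G_k}\big(\theta^{2(\gamma'-\gamma)k}\Pi_k(z)\big)^P<\infty .
\]
Hence $\theta^{2(\gamma'-\gamma)k}\Pi_k(z)$ is almost surely bounded over $k$ and $z\in G_k$. The exceptional set does not depend on $u_0$.

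By \eqref{iter}, $\mathcal X_{z'}(v;r)\le C(\omega)r^{2\gamma}\|u_0\|_2^2$ for all such $z'$ and all $r\le r_0/2$. Campanato's characterisation shows that $v$ is locally $\gamma$-H\"older continuous in the parabolic metric on $(r_0^2,T)\times\T^d$. We let $r_0\to0$ and $T\to\infty$ along sequences. Since $u(t,x)=v(t,x+X_t)$ and $X$ is locally H\"older continuous, the theorem follows.
\end{proof}

\section{Examples}\label{sec:ex}

\subsection{A periodic system that blows up without noise}
Let $d\ge3$. Star\'a and John \cite{SJ} showed that, for a suitable $k>0$, the function
\[
U(t,x)=\frac{x}{\sqrt{k(1-t)+|x|^2}}
\]
solves $\partial_tU=\Div(a(U)\nabla U)$ for $t<1$. Here $a$ is smooth on the closed unit ball and satisfies bounds as in [M]. This solution becomes discontinuous at $(1,0)$. We transfer the example to the torus.

Multiply $U$ by an even cut-off function with values in $[0,1]$ that is supported in $B_{1/4}$ and equals one near the origin. Call the product $\tilde U$. The residual $\partial_t\tilde U-\Div(a(\tilde U)\nabla\tilde U)$ is smooth on $[0,1]\times\T^d$. It has mean zero because $\tilde U$ is odd. So it equals $\Div F$ for a smooth $F$. The map
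\[
\psi(t,x)=Me^{-4\pi^2t}\big(\cos2\pi x_j,\ \sin2\pi x_j\big)_{j\le d}
\]
solves the heat equation and embeds $[0,1]\times\T^d$ into $\R^{2d}$. Hence $F\otimes\nabla\psi/|\nabla\psi|^2=B(\psi)$ for a Lipschitz map $B$ on $\R^{2d}$ with $|B|\le C/M$. The pair $(\tilde U,\psi)$ solves
\[
\partial_t\tilde U=\Div\big(a(\tilde U)\nabla\tilde U+B(\psi)\nabla\psi\big),\qquad\partial_t\psi=\Delta\psi .
\]
Extend $a$ to $\R^d$ by projection onto the ball. For large $M$, this system satisfies [Q1] with $H=I$. Its smooth initial value leads to a discontinuity at time one. With the shell noise of intensity $\mu\ge\mu_0$, Theorem \ref{thm:main} shows that the solution with the same initial value stays H\"older continuous for all times, with probability at least $1-CN^{d+2-p}$.

\subsection{Cross-diffusion systems}
Let $A^{ij}(y)=\delta_{ij}a(y)$, where $a:\mathcal O\to\R^{m\times m}$ is locally Lipschitz and all eigenvalues of $a(y)$ have positive real part. This is normal ellipticity in the sense of Amann \cite{Ama}. The matrix
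\[
H=\int_0^\infty e^{-ta^{T}}e^{-ta}\,dt
\]
is positive definite, depends continuously on $y$, and satisfies $Ha\eta\cdot\eta=\frac12|\eta|^2$. So [Q1*] holds, and Theorem \ref{thm:loc} applies.

An example is the model of Shigesada, Kawasaki and Teramoto \cite{SKT} for $m$ species, without reaction terms:
\[
\partial_tu_i=\Delta\big(u_i\,q_i(u)\big),\qquad q_i(y)=d_i+\sum_ja_{ij}y_j,\qquad d_i>0,\quad a_{ij}\ge0 .
\]
For $y\in\mathcal O=(0,\infty)^m$, conjugation by $\operatorname{diag}(y)$ turns the diffusion matrix into $(\delta_{ij}q_i(y)+a_{ij}y_j)$. This matrix is strictly diagonally dominant with positive diagonal, so its eigenvalues have positive real part. Consequently, for smooth positive data of any size, a suitable shell noise yields a unique, positive, spatially smooth solution for all times, with probability as close to one as we wish. This holds in every dimension $d\ge2$, without any smallness or detailed balance condition on the $a_{ij}$.

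\end{document}
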